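# THE CONTINUOUS SPIN RANDOM FIELD MODEL: PHASE COEXISTENCE WITHOUT SYMMETRY, UP TO THE CRITICAL POINT

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider the lattice $\phi^4$ model in $d\ge3$ with an i.i.d. random field that need be neither symmetric nor bounded. Whenever the model without disorder is ordered and the field is weak, a positive and a negative Gibbs state coexist at a suitable value of the uniform field. When the model without disorder is not ordered, the magnetization has no jump. The proof also covers the Ising model. It uses supermodularity of the free energy in place of the usual sign flip of the disorder.

## I. Introduction

Imry and Ma [IM] predicted that a weak random field destroys ferromagnetic order in two dimensions but not in three. For Ising spins, Aizenman and Wehr [AW] proved the first half. The second is due to Imbrie [Im] at zero temperature and to Bricmont and Kupiainen [BK] at low temperature. Külske [K] treated the $\phi^4$ model by mapping it to a contour model of the type used in [BK]. His theorem needs deep wells, a weak coupling, and a bounded symmetric field.

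Ding and Zhuang [DZ] later found a Peierls argument that flips the field together with the spins. Ding, Liu and Xia [DLX] extended it to all temperatures below the critical one, for Ising spins in a Gaussian field. Low temperature versions for other models are given in [CZLZ] and [JKK].

All these proofs of order use a symmetry of the disorder that exchanges the phases. Without such a symmetry, coexistence can occur only at a uniform field that is not known in advance. Zahradník [Z] sketched a general low temperature scheme for finite spin spaces. We know of no complete proof for non-symmetric fields, even for the Ising model at very low temperature.

Here we remove both the symmetry and the perturbative conditions on the pure model. Consider real spins on $\mathbb Z^d$ with the formal Hamiltonian

$$\frac q2\sum_{x\sim y}(\phi_x-\phi_y)^2+\sum_xV(\phi_x)-\sum_x(\eta_x+h)\phi_x,\qquad V(\phi)=\frac{(\phi^2-m^{*2})^2}{8m^{*2}},\tag{1.1}$$

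where $q,m^*>0$. The $\eta_x$ are i.i.d., and we measure their size by

$$\sigma=(\mathbb E|\eta_0|^p)^{1/p},\qquad p=70d^2.$$

Let $f(h)$ be the quenched pressure, that is, the limit of $\mathbb E\log Z$ per site, and let $f_0(h)$ be the pressure for $\eta=0$. Both are convex. The pure model has spontaneous magnetization $M=f_0'(0+)$ and plus and minus states $\mu^\pm$.

**Theorem 1:** *Let $d\ge3$ and $q,m^*>0$.*

*(i) Suppose $M>0$. For each $\varepsilon\in(0,M)$ there is $\sigma_0>0$ such that, for every law of the disorder with $\sigma\le\sigma_0$, there is a field $h_c$ with*

$$f'(h_c+)\ge M-\varepsilon,\qquad f'(h_c-)\le -M+\varepsilon.\tag{1.2}$$

*Moreover $|h_c|\le C\sigma$, and $h_c=0$ if the law is symmetric.*

*(ii) In this situation there are translation-covariant Gibbs measures $\mu_\eta^\pm$ at $h=h_c$, almost surely distinct, with $\mathbb E\mu^\pm_\eta(\phi_0)=f'(h_c\pm)$. As $\sigma\to0$ they converge weakly to $\mu^\pm$, in probability.*

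*(iii) If $M=0$, then $f$ is differentiable everywhere, for every law with $\sigma<\infty$.*

**Remark:** By (iii), the range of $(q,m^*)$ in (i) is optimal. The moment order $p$ is not meant to be, and $\sigma_0$ is not explicit. We also do not recover two features of the statement in [K]: the fixed boundary condition $+m^*$, and the rate $e^{-c/\sigma^2}$ for the exceptional disorder.

The proof applies more generally. Let $\rho\neq\delta_0$ be an even probability measure on $\mathbb R$ with $\rho(e^{a\phi^2})<\infty$ for all $a$. For a field $g$, consider the weights

$$\exp\Big(q\sum_{x\sim y}\phi_x\phi_y+\sum_xg_x\phi_x\Big)\prod_x\rho(d\phi_x).\tag{1.3}$$

The model (1.1) has $\rho(d\phi)\propto e^{-V(\phi)-dq\phi^2}d\phi$.

Given $\phi$, declare each edge $xy$ open, independently, with probability $1-e^{-2q(\phi_x\phi_y)_+}$. This is the Edwards–Sokal coupling, and the sign of $\phi$ is constant along open paths. Put $\Delta_r=[-r,r]^d$. Let $U_r$ be the event that an open path crosses $\Delta_{8r}\setminus\Delta_r$, and that all open paths crossing $\Delta_{4r}\setminus\Delta_{2r}$ are connected within $\Delta_{8r}\setminus\Delta_r$. We use two properties of the model in zero field.

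**(A1)** In finite volume with free or periodic boundary conditions, condition on $|\phi|$ outside $\Delta_{10r}$ and on the edges not touching $\Delta_{10r}$. The resulting random-cluster probability of $U_r$ tends to $1$ as $r\to\infty$, uniformly in the condition.

**(A2)** There are extremal translation-invariant Gibbs measures $\mu^\pm$, related by the spin flip, with $\mu^\pm(\phi_0)=\pm M\ne0$. Every translation-invariant Gibbs measure with finite second moments is a mixture of them.

**Theorem 2:** *Let $d\ge3$. Parts (i) and (ii) of Theorem 1 hold for every model (1.3) that satisfies (A1) and (A2).*

Property (A1) holds for all $q>q_c(\rho)$, by [GPPS2] for $\phi^4$ and by [GKPPS] for every $\rho$ as above. For $\phi^4$ in $d\ge3$, [GPPS1] shows that $M>0$ is equivalent to $q>q_c(\rho)$, and that (A2) then holds. So Theorem 2 implies Theorem 1(i),(ii). For the Ising model (A2) is proved in [Bo], so Theorem 2 covers that model at all temperatures below the critical one. For other $\rho$, (A2) remains a hypothesis.

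Let us describe the method. Let $\lambda$ be the length of the interval of uniform fields over which the magnetization passes from nearly $-M$ to nearly $M$.

1) The states at the two ends of this interval serve as references for a Peierls estimate. It shows that, inside the interval, most cubes of side $L\sim1/\lambda$ are in a single phase.

2) If both phases occur on cubes of side $L$, an extra field of order $L^{-d/2}$ selects one of them.

Together these give $\lambda\le C\lambda^{d/2}$, which forces a small $\lambda$ to vanish when $d\ge3$. In both steps, volume terms are controlled by a version of Shearer's inequality [CGFS].

Several tools are adapted from earlier work. Excluding intermediate values of the order parameter goes back to [KS]. Our comparison of boundary conditions is related to the surface tension bounds of [AP]. The coarse-graining follows [P] and [BIV]. The chaining argument follows [FFS] and [DZ].

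Chapter II compares boundary conditions. Chapters III and IV prove Peierls estimates without and with disorder. Chapter V proves the theorems. The Appendix contains the concentration estimates.

## II. Free energies and boundary conditions

We work on the torus $T=(\mathbb Z/N\mathbb Z)^d$. All side lengths are powers of $2$, and distances are taken in the sup-norm. We write $\partial A$ for the outer nearest neighbor boundary of $A$.

Let $\mu_g$ be the probability measure with weights (1.3) on $T$, and $\Psi(g)$ its log partition function. Let $\Psi_A(g|\phi)$ be the log partition function in $A$ with boundary condition $\phi$. All these measures satisfy the FKG inequality. We often use the entropy inequality $\nu(F)\le H(\nu|\mu)+\log\mu(e^F)$.

Let $K(x)\propto2^{-|x|}$ be a probability kernel on $T$, and put

$$\|g\|_D^2=\sum_{x\in D}(K*g^2)_x.$$

Constants $C,c$ depend only on $d,q,\rho$, unless a subscript indicates more. We start with a moment bound in the spirit of [LP].

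**Lemma 2.1:** *For every field $g$ and every $S\subset T$,*

$$\log\mu_g\big(e^{\sum_S\phi_x^2}\big)\le C(|S|+\|g\|_S^2).$$

*The same holds on every subgraph of $T$ with free boundary conditions.*

**Proof:** Given $a_0,\epsilon>0$, there is $C'$ such that

$$\log\frac{\rho(e^{a\phi^2+y\phi})}{\rho(e^{y\phi})}\le a(C'+\epsilon y^2)\qquad(0\le a\le a_0,\ y\in\mathbb R).$$

For $a=a_0$, use $\rho(e^{y\phi})\ge1$ and $y\phi\le a_0\epsilon y^2+\phi^2/(4a_0\epsilon)$. For smaller $a$, use Jensen's inequality.

Put $k=K*1_S/K(0)$. Then $1_S\le k\le C$, and $k$ varies by a bounded factor between neighbors. Let $\mathcal L(u)=\log\mu_g(e^{\sum u_x\phi_x^2})$, a convex function with $\mathcal L(0)=0$. Given the odd spins, the even spins are independent. So the single-site bound with small $\epsilon$ gives

$$\mathcal L(2k1_{\rm even})\le C\sum_xk_x(1+g_x^2)+\mathcal L(k/2),$$

and likewise for the odd sites. By convexity, $\mathcal L(k)\le C\sum_xk_x(1+g_x^2)+\frac12\mathcal L(k)$. This proves the claim. ◇

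In particular $\mu_g(\phi_x^2)\le C(1+K*g^2)_x$. By interpolation, on $T$ and on its subgraphs,

$$|\Psi(g)-\Psi(g')|\le C\sum_x|g_x-g'_x|\,\big(1+K*(g^2+g'^2)\big)_x^{1/2}.\tag{2.1}$$

By Jensen's inequality in both directions, deleting edges changes $\Psi(g)$ by at most $C\sum(1+K*g^2)_x$, summed over their endpoints. Hence $f_N(h)=\mathbb E\Psi(\eta+h)/|T|$ converges to $f(h)$, and cubes with free boundary conditions have the same limit. For $|h|,\sigma\le1$, (2.1) gives $|f(h)-f_0(h)|\le C\sigma$.

**Lemma 2.2:** *Let $(g,g')$ be a translation-invariant random pair of square integrable fields. Suppose that always $g\le g'$, or that always $g\ge g'$. Then for every $A\subset T$,*

$$\mathbb E\Psi(g1_A+g'1_{A^c})-\mathbb E\Psi(g')\le\frac{|A|}{|T|}\big(\mathbb E\Psi(g)-\mathbb E\Psi(g')\big).$$

**Proof:** Let $F(A)$ be the left side minus the right side. The mixed second derivatives of $\Psi$ are non-negative by FKG, so

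$$F(A\cup B)+F(A\cap B)\ge F(A)+F(B).$$

The maximizers of $F$ are therefore closed under unions. They are also closed under translations, so $\emptyset$ or $T$ is a maximizer. But $F(\emptyset)=F(T)=0$. ◇

We now fix parameters, in the following order:

- a small tolerance $\zeta>0$, and $R=\log(1/\zeta)$;
- a field $t\in(0,\frac12)$ with $f_0(2t)-f_0(t)\le t(M+\zeta)$;
- a large length $\ell$.

The side $N$ is always taken large last. We tile $T$ by cubes of side $\ell$, called *blocks*, and put $\pi^\pm=\mu_{\pm t}$. By convexity, for every fixed $t'>0$ and large $N$,

$$\mu_{t'}(\phi_0)\ge M-\zeta.\tag{2.2}$$

The next lemma shows that boundary conditions with nearly maximal magnetization have nearly the same effect on free energies.

**Lemma 2.3:** *Let $D$ be a union of blocks, and let $A_1,\dots,A_\ell$ have pairwise disjoint boundaries contained in $D$. Let $g,g'$ be fields, and put $F(\phi)=\sum_j\Psi_{A_j}(g'|\phi)$. For every probability measure $\nu$ with $H=H(\nu|\mu_g)<\infty$,*

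$$|\nu(F)-\pi^\pm(F)|\le C_1R\sum_{x\in D}\big(M\mp\nu(\phi_x)\big)+CR\zeta|D|+C_\zeta\big(H+\|g\|_D^2+\|g'\|_D^2\big).$$

*Here $C_1>0$ depends only on $d,q,\rho$.*

**Proof:** By symmetry we may take the upper signs. Put $g^*=|g|+t$.

*Step 1: magnetization.* For every block $B$ we claim

$$\sum_{x\in B}\mu_{g^*}(\phi_x)\le(M+2\zeta)|B|+C_\zeta\|g\|_B^2.\tag{2.3}$$

Given the outside spins, the law in $B$ is the free measure with field $t+y$, where $y$ is $|g|$ plus the boundary field. By convexity, its total magnetization is at most

$$t^{-1}\big[\Psi_B(2t+y|0)-\Psi_B(t+y|0)\big].$$

By (2.1), removing $y$ changes this by at most $\frac\zeta3|B|+C_\zeta\sum_By_x^2$. By Lemma 2.1, the mean of $\sum_By_x^2$ is at most $C\ell^{d-1}+C\|g\|_B^2$. For large $\ell$, (2.3) follows from the choice of $t$.

*Step 2: a coupling.* Let $G$ be a function of $\phi_D$ that is 1-Lipschitz for the 1-norm, and put $\Sigma=\sum_D\phi_x$. Then $G+\Sigma$ is increasing and $G-\Sigma$ is decreasing.

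The measure $\tilde\mu\propto e^{t(G+\Sigma)/2}\mu_g$ has a decreasing density with respect to $\mu_{g^*}$. The entropy inequality, Jensen's inequality and FKG give

$$\nu(G+\Sigma)\le\frac{2H}t+\tilde\mu(G+\Sigma)\le\frac{2H}t+\mu_{g^*}(G+\Sigma).$$

Also $\mu_{g^*}(G-\Sigma)\le\pi^+(G-\Sigma)$. Therefore

$$\nu(G)-\pi^+(G)\le\frac{2H}t+2\mu_{g^*}(\Sigma)-\pi^+(\Sigma)-\nu(\Sigma).$$

By Kantorovich duality, (2.2) and (2.3), there is a coupling of $\phi\sim\nu$ and $\phi'\sim\pi^+$ on $D$ with

$$\mathbf E\sum_D|\phi_x-\phi'_x|\le\sum_D\big(M-\nu(\phi_x)\big)+5\zeta|D|+C_\zeta(H+\|g\|_D^2).\tag{2.4}$$

*Step 3: large spins.* Put $\tau_x=(|\phi_x|-R)_+$, and define $\tau'$ from $\phi'$ in the same way. We have $e^{\tau_x^2}\le1+e^{\phi_x^2-R^2}$. Expanding the product over $D$ and using Lemma 2.1,

$$\log\mu_g\big(e^{\sum_D\tau_x^2}\big)\le\sum_D\log\big(1+e^{C-R^2+C(K*g^2)_x}\big)\le\zeta|D|+C\|g\|_D^2.$$

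Together with $\pi^+(\tau_x^2)\le e^{C-R^2}\le\zeta$, this gives

$$\mathbf E\sum_D(\tau_x^2+\tau_x'^2)\le2\zeta|D|+H+C\|g\|_D^2.\tag{2.5}$$

*Step 4.* A boundary condition acts as a field, and each $y\in D$ lies in at most one $\partial A_j$. So by Lemma 2.1, on the segment from $\phi$ to $\phi'$,

$$|\partial_{\phi_y}F|\le CR+C\big(K*[g'^2+(\tau^2+\tau'^2)1_D]\big)_y^{1/2}.$$

Use $ab\le a^2+b^2$ and $|\phi_y-\phi_y'|^2\le4R|\phi_y-\phi'_y|+2\tau_y^2+2\tau_y'^2$. We get

$$|F(\phi)-F(\phi')|\le CR\sum_D|\phi_y-\phi_y'|+C\sum_D(\tau_y^2+\tau_y'^2)+C\|g'\|_D^2.$$

Now insert (2.4) and (2.5). ◇

## III. The Peierls estimate without disorder

Let $m_B$ be the mean of $\phi$ over $B$. Give a block the *label* $s_B=\pm1$ if $|m_B\mp M|\le\zeta$, and $s_B=0$ otherwise. Let $\tilde B$ be the union of $B$ and the $3^d-1$ blocks touching it. Call $B$ *good* if all blocks in $\tilde B$ have the same non-zero label, and *bad* otherwise.

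**Proposition 3.1:** *For small $\zeta$, for $\ell\ge\ell_0(\zeta)$, and for every set $\Gamma$ of blocks,*

$$\mu_0(\text{all blocks of }\Gamma\text{ are bad})\le e^{-\kappa\#\Gamma},\qquad\kappa=\zeta^{1-\frac1{2d}}\ell^{d-1}.$$

What matters is that $\kappa$ is much larger than $R\zeta\ell^{d-1}$, the error that Lemma 2.3 will produce per block. We first prove a volume order bound, by the standard entropy argument (compare [FO]). In this chapter all measures include the open edges.

**Lemma 3.2:** *Let $Y$ be a local function of spins and edges, of at most linear growth in the spins, with $\mu^\pm(Y)<\theta$. Let $Y_x$ be its translates, and fix $r$. There is $c>0$ such that, for large $\ell$ and every union $D$ of blocks, the average of $Y_x$ over $D\cap r\mathbb Z^d$ is at least $\theta$ with $\mu_0$-probability at most $e^{-c|D|}$.*

**Proof:** Otherwise there is a sequence with $\ell\to\infty$ along which the measures conditioned on these events have relative entropy $o(|D|)$. View them from a uniform point of $D\cap r\mathbb Z^d$. By Lemma 2.1 and the entropy inequality, their second moments are bounded. Let $\nu$ be a limit point. It is $r\mathbb Z^d$-invariant.

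Fix cubes $Q\subset Q'$ with $\partial Q\subset Q'$. Split $D\cap r\mathbb Z^d$ into boundedly many classes such that, within each class, the translates of $Q'$ are disjoint. Under $\mu_0$, the corresponding translates of $Q$ are conditionally independent given their exterior. Their conditional relative entropies therefore add up to $o(|D|)$.

By Pinsker's inequality, the law in $Q$ given the spins in $Q'\setminus Q$ approaches the Gibbs kernel in total variation, on average. This kernel is continuous in total variation in the boundary spins. Hence $\nu$ is a Gibbs measure with Edwards–Sokal edges, and $\nu(Y)\ge\theta$.

By (A2), the translation average of $\nu$ is a mixture of $\mu^\pm$. Since $\nu$ is bounded by $r^d$ times this mixture and $\mu^\pm$ are extremal, $\nu$ is itself such a mixture. This contradicts $\mu^\pm(Y)<\theta$. ◇

**Lemma 3.3:** *For each $\zeta\in(0,M)$ there is $c(\zeta)>0$ such that the bound of Proposition 3.1 holds for large $\ell$, with $c(\zeta)\ell^{d-1}$ in place of $\kappa$.*

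**Proof:** Put $\theta=3^{-d}\zeta/(1+2M)$. For $x\in r\mathbb Z^d$, let $\chi_x$ be the sign of the crossing paths if the translate of $U_r$ to $x$ occurs, and let $\chi_x=0$ otherwise. Neighboring non-zero values agree, because a path crossing the large annulus around one point crosses the small annuli around both.

By (A1) and the domination theorem of [LSS], the set $\{\chi\ne0\}$ dominates Bernoulli site percolation with a parameter that tends to $1$ as $r\to\infty$. By [DP], for a parameter close enough to $1$, a large cube of side $k$ contains an open cluster of density at least $1-\theta$, except with probability $e^{-ck^{d-1}}$. In disjoint cubes these Bernoulli events are independent.

Put $Y=|m_{[0,r)^d}-M\chi_0|$. We claim that $\mu^\pm(Y)\to0$ as $r\to\infty$. By (A2) the torus measures converge to $\frac12(\mu^++\mu^-)$, so $\mu^\pm(U_r)\to1$. Flipping a finite cluster preserves $\mu^+$, so $M=\mu^+(\phi_0;\,0\leftrightarrow\infty)$. By ergodicity, $\mu^+$ almost surely has an infinite positive cluster. Hence $\mu^+(\chi_0=1)\to1$, and the claim follows from the ergodic theorem.

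Fix $r$ so large that the percolation bound applies and $\mu^\pm(Y)<\theta$. Suppose that $\tilde B\cap r\mathbb Z^d$ contains a cluster of $\{\chi\neq0\}$ of density at least $1-\theta$, and that the average of $Y_x$ over this set is less than $\theta$. Then $B$ is good, by the choice of $\theta$.

Among the blocks of $\Gamma$, choose at least $5^{-d}\#\Gamma$ with disjoint $\tilde B$. If all are bad, at least half of them violate the same one of the two conditions. There are at most $2^{\#\Gamma}$ choices for this subset. The percolation bound and Lemma 3.2 finish the proof. ◇

**Proof of Proposition 3.1:** Put $\theta=\zeta/(8R)$ and divide the blocks into *cells* of side $\ell/k$, where $k$ is large depending on $\zeta$. Define coarse labels of cells with tolerance $M/2$, and fine labels with tolerance $\zeta/4$. We claim that, for a small constant $c_1=c_1(d)$, every bad block $B$ has one of three properties:

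(a) $\tilde B$ contains at least $c_1\theta^{1-1/d}k^{d-1}$ cells that are bad for the coarse labels;

(b) $\tilde B$ contains at least $\theta k^d$ cells that are bad for the fine labels;

(c) $\sum_{\tilde B}(|\phi_x|-R)_+\ge\zeta\ell^d/4$.

Suppose all three fail. Cells with label $0$, and adjacent cells with different labels, are bad. So by the isoperimetric inequality in the cube $\tilde B$, all but $\theta k^d$ cells carry one and the same coarse label $s\ne0$. As (b) fails, all but $2\theta k^d$ cells have their mean within $\zeta/4$ of $sM$. As (c) fails, every block in $\tilde B$ has its mean within

$$\zeta/4+2\theta(R+M)+\zeta/4\le\zeta$$

of $sM$. So $B$ is good, which proves the claim.

As before, select at least $5^{-d}\#\Gamma/3$ blocks with disjoint $\tilde B$ that share one property. The number of choices of blocks and cells is at most $e^{C_k\#\Gamma}$, independently of $\ell$. The exponential cost per selected block is at least

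- $c(M/2)\,c_1\theta^{1-1/d}\ell^{d-1}$ for (a), by Lemma 3.3;
- $c(\zeta/4)\,\theta k\ell^{d-1}\ge\ell^{d-1}$ for (b), by Lemma 3.3 and the choice of $k$;
- $c_\zeta\ell^d$ for (c), by Lemma 3.2, since $\mu^\pm((|\phi_0|-R)_+)\le e^{C-R^2}$.

Since $\theta^{1-1/d}/\zeta^{1-1/(2d)}\to\infty$ as $\zeta\to0$, the proposition follows. ◇

## IV. The Peierls estimate with disorder

A *contour* is a connected component of the set of bad blocks, where touching blocks count as adjacent. Given $n\ge1$, call a contour *small* if it fits into a cube with $n-1$ blocks per side, and *large* otherwise. A large contour has at least $n$ blocks. Let $\Gamma_n$ be the set of blocks in large contours. We first erase the small contours.

**Lemma 4.1:** *For $n$ a power of $2$ and $N$ large, there is a function $u$ on blocks, depending covariantly on the labels, with the following properties.*

*(a) It takes equal values on touching blocks outside $\Gamma_n$.*

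*(b) On blocks at block distance $1$ or $2$ from $\Gamma_n$, we have $u=s\ne0$.*

*(c) The number of blocks with $u\ne s$ is at most $\sum_{n'<n}2n'\#\Gamma_{n'}$, summed over powers of $2$.*

**Proof:** If $s$ is not constant on a cube of $2^d$ blocks, then all these blocks are bad and belong to one contour. For a contour $\gamma$, let $\alpha_\gamma$ be the discrete gradient of $s$ on edges with both ends in $\gamma$, and $0$ elsewhere. On each such cube, $\alpha_\gamma$ is either zero or the gradient of $s$. So it is curl-free.

If $\gamma$ is small, $\alpha_\gamma$ is therefore the gradient of a function $u_\gamma$ that vanishes outside the bounding box of $\gamma$. Put $u=s-\sum_{\gamma\text{ small}}u_\gamma$. It is constant on every cube of $2^d$ blocks not contained in $\Gamma_n$, which gives (a).

A large contour together with the blocks touching it is connected, avoids each small $\gamma$, and leaves the box of $\gamma$. So all $u_\gamma$ vanish there. The blocks at distance $1$ from $\Gamma_n$ are good, and (b) follows using (a).

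Finally, $u_\gamma$ vanishes on lines in the first coordinate direction that miss $\gamma$. Its support thus has at most $\#\gamma$ times the width of $\gamma$ blocks. This gives (c). ◇

Put $m_N(h)=f_N'(h)=\mathbb E\mu_{\eta+h}(\phi_0)$. Constants $C_\ell$ may depend on both $\zeta$ and $\ell$.

**Proposition 4.2:** *For small $\zeta$ and large $\ell$, the following holds whenever $\lambda_0$ is small enough. Suppose that $0<\sigma,\lambda\le\lambda_0$, that $h^\pm\in[-\lambda_0,\lambda_0]$, and that*

$$0\le h^+-h^-\le\lambda,\qquad\pm m_N(h^\pm)\ge M-10\zeta.$$

*Then for $h\in[h^-,h^+]$, for $n$ a power of $2$, and for $N$ large depending on $n$ and $\lambda$,*

$$\frac{\ell^d}{|T|}\,\mathbb E\mu_{\eta+h}(\#\Gamma_n)\le\frac C{\kappa n^2}+C_\ell\lambda.$$

**Proof:** Put $\xi=\eta+h$. The *pattern* of a configuration consists of $\Gamma_n$ and the values of $u$ outside $\Gamma_n$. If $\Gamma_n=\emptyset$, we record nothing more.

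Fix a pattern $P=(\Gamma,u)$ with $\Gamma\ne\emptyset$ and positive probability. By Lemma 4.1, $u=\pm1$ outside $\Gamma$. Let $\nu=\mu_\xi(\cdot|P)$. Its relative entropy is $H=-\log\mu_\xi(P)$, and we want to bound $H$ from below. We use the following sets:

- $\Lambda$ is the union of the blocks within block distance $2$ of $\Gamma$;
- $D^\pm$ is the union of the blocks at block distance exactly $2$ with $u=\pm1$;
- for $1\le j\le\ell$, $A_j^\pm$ is the set of sites with $u=\pm1$ whose distance from the blocks of $\Gamma$ exceeds $\ell+j$.

The boundaries $\partial A_j^\pm$ are disjoint subsets of $D^\pm$. The sets $A_j^+$ and $A_j^-$ are not adjacent, and their union contains $T\setminus\Lambda$. Define

$$W^\pm(g)=\frac1\ell\sum_j\pi^\pm\big[\Psi_{A_j^\pm}(g|\phi)\big],\qquad\mathcal E=R\zeta\ell^{d-1}\#\Gamma.$$

Since $|\Lambda|\le(5\ell)^d\#\Gamma$, we can take $\lambda_0$ so small that all terms $C_\ell\lambda_0|\Lambda|$ below are at most $\mathcal E$.

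*Step 1: removing the field.* Let $A=A_j^+\cup A_j^-$. The event $\mathcal B$ that all blocks of $\Gamma$ are bad depends only on the spins in $A^c$. Hence

$$e^{\Psi(0)}\mu_0(\mathcal B)=e^{\Psi(\xi)}\mu_\xi\Big[1_{\mathcal B}\exp\Big(\Psi_A(0|\phi)-\Psi_A(\xi|\phi)-\sum_{A^c}\xi_x\phi_x\Big)\Big].$$

Restrict the right side to $P$, and apply Jensen's inequality and Proposition 3.1:

$$H\ge\kappa\#\Gamma+\Psi(\xi)-\Psi(0)-\nu\big[\Psi_A(\xi|\phi)-\Psi_A(0|\phi)\big]-\nu\Big[\sum_\Lambda|\xi_x\phi_x|\Big].$$

By Lemma 2.1 and the entropy inequality, the last expectation is at most $\frac\zeta\ell(H+C|\Lambda|)+C_\ell\|\xi\|_\Lambda^2$.

Now average over $j$. Under $\nu$, the blocks of $D^\pm$ have label $\pm1$, so Lemma 2.3 lets us replace $\nu$ by $\pi^\pm$. The errors proportional to $H$ add up to $C_\zeta H/\ell$, which is at most $H$ for large $\ell$. Thus

$$2H\ge\kappa\#\Gamma+\Psi(\xi)-\Psi(0)-\sum_\pm\big(W^\pm(\xi)-W^\pm(0)\big)-C\mathcal E-C_\ell\|\eta\|_\Lambda^2.\tag{4.1}$$

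*Step 2: the free energies of the two regions.* For any fields $g,g'$ and any set $A$, Jensen's inequality gives

$$\mu_{g'}\big[\Psi_A(g|\phi)-\Psi_A(g'|\phi)\big]\le\Psi(g1_A+g'1_{A^c})-\Psi(g').$$

Applying Lemma 2.3 to $\mu_{g'}$, which has zero relative entropy, we obtain

$$\begin{aligned}W^+(g)-W^+(g')\le{}&\frac1\ell\sum_j\big[\Psi(g1_{A_j^+}+g'1_{T\setminus A_j^+})-\Psi(g')\big]\\&+\frac{2C_1R}\ell\sum_{D^+}\big(M-\mu_{g'}(\phi_x)\big)+C\mathcal E+C_\ell(\|g\|_\Lambda^2+\|g'\|_\Lambda^2).\end{aligned}\tag{4.2}$$

Let $\eta'$ be an independent copy of $\eta$, with expectation $\mathbb E'$. Put

$$g_1=\eta'+h^+,\qquad g_2=|g_1|+\lambda,\qquad g_3=\lambda.$$

Apply (4.2) to the pairs $(\xi,g_1)$, $(g_1,g_2)$, $(g_2,g_3)$, add the three bounds, and take $\mathbb E'$.

Each $\mu_{g_i}$ has mean magnetization at least $M-10\zeta$, by hypothesis for $g_1$, and by FKG and (2.2) for $g_2$ and $g_3$. So the second lines of (4.2) contribute at most $C\mathcal E+C_\ell\|\eta\|_\Lambda^2$.

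The last two pairs are ordered, so Lemma 2.2 applies to them. Their first lines contribute at most

$$a^+\big(\mathbb E'\Psi(g_1)-\Psi(\lambda)\big),\qquad\text{where}\quad a^\pm=\frac1{\ell|T|}\sum_j|A_j^\pm|.$$

Next replace $h^+$ by $h$, and the field $g_3=\lambda$ by $0$. By (2.1) this costs at most $C\lambda\sum_T(1+\eta_x^2)$. Put

$$X_A=\Psi(\eta1_A+\eta'1_{A^c}+h)-\Psi(\eta'+h).$$

We arrive at the upper sign of

$$\begin{aligned}W^\pm(\xi)-W^\pm(0)\le{}&a^\pm\big(\mathbb E\Psi(\xi)-\Psi(0)\big)+\frac1\ell\sum_j\mathbb E'X_{A_j^\pm}\\&+C\mathcal E+C_\ell\|\eta\|_\Lambda^2+C\lambda\sum_T(1+\eta_x^2).\end{aligned}\tag{4.3}$$

The lower sign follows in the same way, from $g_1=\eta'+h^-$, $g_2=-|g_1|-\lambda$ and $g_3=-\lambda$.

*Step 3: summing over patterns.* Insert (4.3) into (4.1). We have $a^++a^-\le1$, and $\Psi(\xi)\ge\Psi(0)$ by Jensen's inequality. So the volume terms leave at worst $-|\Psi(\xi)-\mathbb E\Psi(\xi)|$. For small $\zeta$ we have $C\mathcal E\le\kappa\#\Gamma/4$.

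Every component of $\Lambda$ has at least $n$ sites. By Lemma A.2, both $\mathbb E'X_{A_j^\pm}$ and $\|\eta\|_\Lambda^2$ are at most $C\sigma|\Lambda|+Z$. Here $Z\geq0$ does not depend on the pattern, and $\mathbb EZ\le C\sigma n^{-2}|T|$. Consequently

$$-2\log\mu_\xi(P)\ge\frac\kappa2\#\Gamma-Z',\qquad Z'=C_\ell Z+|\Psi(\xi)-\mathbb E\Psi(\xi)|+C\lambda\sum_T(1+\eta_x^2).\tag{4.4}$$

This holds trivially for the empty pattern too. By (A.2), for small $\lambda_0$ and large $N$,

$$\mathbb EZ'\le(n^{-2}+C_\ell\lambda)\,|T|/\ell^d.$$

A pattern is determined by a collection of connected sets of at least $n$ blocks, with signs on the blocks touching them. The usual count of connected sets gives, for some $C_2=C_2(d)$,

$$\sum_Pe^{-C_2\#\Gamma(P)}\le\exp\big(e^{-n}|T|/\ell^d\big).$$

By Jensen's inequality, therefore,

$$-\sum_P\mu_\xi(P)\log\mu_\xi(P)\le C_2\,\mu_\xi(\#\Gamma_n)+e^{-n}|T|/\ell^d.$$

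Average (4.4) with the weights $\mu_\xi(P)$, and take $\ell$ so large that $\kappa\ge8C_2$. Taking the expectation over the disorder proves the proposition. ◇

## V. Proof of phase coexistence

Fix $\zeta$ small and then $\ell$ large. The function $m_N$ is continuous and strictly increasing. We have $f_0(h)\ge f_0(0)+M|h|$ and $|f-f_0|\le C\sigma$ on $[-1,1]$. So if $\sigma\le c\zeta\lambda_0$ and $N$ is large, convexity gives $\pm m_N(\pm\lambda_0/2)\ge M-2\zeta$. We can therefore define $h_N^\pm\in[-\lambda_0/2,\lambda_0/2]$ by

$$m_N(h_N^\pm)=\pm(M-10\zeta).$$

**Proposition 5.1:** *If $\lambda_0$ is small enough, then for each $\lambda\le\lambda_0$ and all large $N$,*

$$h_N^+-h_N^-\le\lambda\quad\Longrightarrow\quad h_N^+-h_N^-\le\lambda/2.$$

**Proof:** Choose $h\in[h_N^-,h_N^+]$ with $m_N(h)=0$. Put $\xi=\eta+h$, and write $\mathbf E=\mathbb E\mu_\xi$ for the joint expectation. Let $n$ be the largest power of $2$ not exceeding $c_\ell/\lambda$, where $c_\ell$ is small and $\lambda_0\le c_\ell$. Tile $T$ by cubes $Q$ of side $L=n\ell$.

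*Most cubes are in one phase.* Take two blocks in the same cube, and fix a path of at most $dn$ blocks joining them. By Lemma 4.1 they have the same non-zero label, unless one of them is bad, or one of them has $u\neq s$, or the path meets $\Gamma_n$. By invariance under block translations and Proposition 4.2, this exception has joint probability at most

$$C\sum_{n'\le n}n'\Big(\frac1{\kappa n'^2}+C_\ell\lambda\Big)\le\frac C\kappa+C_\ell\lambda n\le\zeta^3.$$

The sum runs over powers of $2$, and the last step uses the choice of $\ell$ and $c_\ell$.

Let $s_Q=1$ if a fixed corner block of $Q$ has label $1$, and $s_Q=-1$ otherwise. By Cauchy–Schwarz and Lemma 2.1, $\mathbf E|m_Q-Ms_Q|\le2\zeta$. Let $S$ be the union of the cubes with $s_Q=1$. Since $\mathbf Em_Q=0$ and $\zeta$ is small,

$$\mathbf E|S|\ge|T|/4,\qquad\mathbf E\sum_S\phi_x\ge(M-8\zeta)\,\mathbf E|S|.\tag{5.1}$$

*A small field selects the phase.* Put $\delta=\lambda/4$. There are $2^{|T|/L^d}$ unions $S'$ of cubes. For each fixed $S'$, the function

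$$\exp\Big(\delta\sum_{S'}\phi_x-\Psi(\xi+\delta1_{S'})+\Psi(\xi)\Big)$$

has $\mu_\xi$-mean one. Summing over $S'$ and using Jensen's inequality,

$$\delta\,\mathbf E\sum_S\phi_x\le\mathbf E\big[\Psi(\xi+\delta1_S)-\Psi(\xi)\big]+|T|L^{-d}.$$

By (A.2),

$$\mathbb E\max_{S'}\big[\Psi(\xi+\delta1_{S'})-\mathbb E\Psi(\xi+\delta1_{S'})\big]\le C|T|L^{-d/2}.$$

For each fixed $S'$, Lemma 2.2 and convexity give

$$\mathbb E\Psi(\xi+\delta1_{S'})-\mathbb E\Psi(\xi)\le|S'|\,\delta\,m_N(h+\delta).$$

Combining these three bounds with (5.1), we obtain

$$m_N(h+\delta)\ge M-8\zeta-\frac{CL^{-d/2}}\delta\ge M-8\zeta-C_\ell\lambda^{d/2-1}.$$

Since $d\ge3$, the right side exceeds $M-10\zeta$ when $\lambda_0$ is small. Hence $h_N^+\le h+\lambda/4$. The same argument with $S^c$ and $-\delta$ gives $h_N^-\ge h-\lambda/4$. ◇

**Proof of Theorem 2, and hence of Theorem 1(i),(ii):** Take $10\zeta\le\varepsilon$. The case $\sigma=0$ is trivial. Otherwise, iterating Proposition 5.1 from $\lambda=\lambda_0$ gives $h_N^+-h_N^-\to0$. Let $h_c$ be a common limit point. Since the convex functions $f_N$ converge to $f$, (1.2) follows.

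In particular, $h_c$ is the unique minimizer of $f$. It is therefore $0$ for a symmetric law. In general,

$$M|h_c|\le f_0(h_c)-f_0(0)\le f(h_c)-f(0)+C\sigma\le C\sigma.$$

Next choose $h_i\downarrow h_c$ and $N_i\to\infty$ with $m_{N_i}(h_i)\to f'(h_c+)$. By Lemma 2.1, the joint laws $\mathbb P(d\eta)\mu_{\eta+h_i}(d\phi)$ are tight and have bounded second moments. Take a limit point, which is translation invariant, and let $\mu^+_\eta$ be its conditional law of $\phi$ given $\eta$.

The Gibbs kernels are continuous in the field and in the boundary spins. So $\mu_\eta^+$ is almost surely a Gibbs measure for $\eta+h_c$. It is covariant, and $\mathbb E\mu_\eta^+(\phi_0)=f'(h_c+)$. Construct $\mu_\eta^-$ likewise. By the ergodic theorem, the spatial averages of $\mu_\eta^\pm(\phi_x)$ equal $f'(h_c\pm)$ almost surely, so the two measures differ.

Finally, let $\sigma\to0$ along any sequence of laws. The laws of the random measures $\mu_\eta^+$ are tight, and every limit is concentrated on Gibbs measures of the pure model. By (1.2), the barycenter of such a limit is a translation-invariant Gibbs measure with magnetization at least $M$. By (A2) it equals $\mu^+$. As $\mu^+$ is extremal, the limit is the point mass at $\mu^+$. The same holds for $\mu_\eta^-$. ◇

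**Proof of Theorem 1(iii):** Ding, Song and Sun [DSS] proved the following inequality for ferromagnetic Ising spins $\omega_x$ on a finite graph, with an arbitrary field $g$ and a field $a\ge0$:

$$\langle\omega_x\rangle_{g+a}-\langle\omega_x\rangle_{g-a}\le2\langle\omega_x\rangle_a.$$

A $\phi^4$ spin is a limit of positive multiples of sums of ferromagnetically coupled Ising spins [SG], so the inequality passes to $\mu_g$. Hence $m_N(h+a)-m_N(h-a)\le2\mu_a(\phi_0)$ for constants $a>0$. Letting $N\to\infty$ and then $a\downarrow0$ gives $f'(h+)-f'(h-)\le2M$. ◇

## Appendix

Let $0<\sigma\le1$, and let $\eta'$ be an independent copy of $\eta$. Put

$$v_x=1+(\eta_x^2+\eta_x'^2)/\sigma^2,\qquad w=K*v.$$

For a deterministic field $b$ with $|b|\le2$, put

$$X_A=\Psi(\eta1_A+\eta'1_{A^c}+b)-\Psi(\eta'+b).$$

Condition on the unordered pairs $\{\eta_x,\eta_x'\}$. What remains is an independent fair coin at each site. By (2.1), turning the coin at $x$ changes each of these free energies by at most $C\sigma w_x$.

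Given the coins outside $A\triangle A'$, the difference $X_A-X_{A'}$ changes sign when all coins in $A\triangle A'$ are turned. So its conditional mean is zero, and the bounded differences inequality gives

$$\mathbb P\big(|X_A-X_{A'}|>y\ \big|\ \text{pairs}\big)\le2\exp\Big(-\frac{cy^2}{\sigma^2\sum_{A\triangle A'}w_x^2}\Big).\tag{A.1}$$

Take $A=T$ and $A'=\emptyset$, and use a union bound and Jensen's inequality. For any $J$ such fields $b_1,\dots,b_J$, we get

$$\mathbb E\max_i\big|\Psi(\eta+b_i)-\mathbb E\Psi(\eta+b_i)\big|\le C\sigma\sqrt{|T|\log(2J)}.\tag{A.2}$$

Let $\mathcal L_n$ be the family of subsets of $T$ all of whose components, for sup-norm adjacency, have at least $n$ sites. It includes the empty set. We assume $N\ge n^2$.

By depth-first search, each $\Lambda\in\mathcal L_n$ is covered by at most $3|\Lambda|/n$ walks with at most $n$ vertices each. No site starts more than $3^d$ of these walks. We first need a greedy lattice animal bound (compare [CGGK]).

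**Lemma A.1:** *There is $C_3$ such that*

$$Z_0=\max_{\Lambda\in\mathcal L_n}\Big(\sum_\Lambda w_x^{4d+2}-C_3|\Lambda|\Big)\qquad\text{satisfies}\qquad\mathbb EZ_0\le Cn^{-2}|T|.$$

**Proof:** By Jensen's inequality and the translation invariance of $\mathcal L_n$, we may replace $w_x^{4d+2}$ by $Y_x=v_x^{4d+2}$. These variables are i.i.d. and at least $1$. They satisfy $\mathbb EY_x^{4d+9}\le C$, because $(8d+4)(4d+9)\le p$.

Let $G$ be the largest sum of $Y$ over the range of a walk from $0$ with at most $n$ vertices. By the covering above, it suffices to show that $\mathbb E(G-Cn)_+\le Cn^{-2}$.

The values $Y_x>n^{1/4}$ within distance $n$ of $0$ have a total of mean at most $Cn^dn^{-(4d+8)/4}=Cn^{-2}$.

Now consider the values in $[2^i,2^{i+1})$, where $2^i\le n^{1/4}$. Put $r=4^i$. A site has such a value with probability at most $Cr^{-d}$. The walk is covered by $Cn/r$ cubes of the grid of mesh $r$, and there are at most $e^{Cn/r}$ such covers. In a fixed cover, the number of these sites has exponential moment at most $e^{Cn/r}$.

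So the maximal number of these sites on a walk exceeds $Cn/r$ by an amount of mean at most $e^{-n/r}\le e^{-\sqrt n}$. Multiply by $2^{i+1}$ and sum over $i$. ◇

**Lemma A.2:** *Let $d\ge3$. There is $Z=Z(\eta)\ge0$ with $\mathbb EZ\le C\sigma n^{-2}|T|$ such that, for all $\Lambda\in\mathcal L_n$ and all $A$ with $\partial A\subset\Lambda$,*

$$\max\big(\mathbb E'X_A,\ \|\eta\|_\Lambda^2\big)\le C\sigma|\Lambda|+Z.$$

**Proof:** Put $k_0=Z_0+n^{-2}|T|$. We have $\|\eta\|_\Lambda^2\le\sigma^2\sum_\Lambda w_x\le C\sigma(|\Lambda|+k_0)$, so it remains to treat $X_A$.

Condition on the pairs, which determine $k_0$, and fix $k\ge k_0$. Let $\mathcal A_k$ be the family of sets $A$ with $\partial A\subset\Lambda$ for some $\Lambda\in\mathcal L_n$ with $|\Lambda|\le k$. Such a set has at most $2dk$ boundary edges.

For $0\le j\le J=\log_2N$, let $A_j$ be the union of the dyadic cubes of side $2^j$ that are more than half filled by $A$. Put $A_{J+1}=\emptyset$. Apply the isoperimetric inequality in one cube, and in the union of two adjacent cubes. This gives two facts.

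- The set $A\triangle A_j$ has at most $C2^jk$ sites, all within distance $2^j$ of $\Lambda$.
- The boundary of $A_j$ consists of at most $Ck2^{-j(d-1)}$ faces of cubes, each belonging to a cube that meets $\Lambda$.

*Variances.* The $2^{j+1}$-neighborhood of $\Lambda$ belongs to $\mathcal L_n$ and has at most $C2^{jd}k$ sites. Since $w_x^2\le2^{j/2}+2^{-jd}w_x^{4d+2}$, the definition of $Z_0$ gives

$$\sum_{A_j\triangle A_{j+1}}w_x^2\le C2^{3j/2}k.\tag{A.3}$$

This also holds for $j=J$, because $|T|\le n^2k\le2^Jk$.

*Counting.* We claim that $A_j$ takes at most $e^{Ce_j}$ values on $\mathcal A_k$, where $e_j=k(j+1)2^{-j(d-1)}$. Put $r=2^{jd}$.

If $r\le n$, cover $\Lambda$ by at most $3k/n$ walks as above. Since $|T|\le n^2k$, their starting points can be chosen in at most $e^{C(k/n)\log(2n)}$ ways. Record also every $r$-th position of each walk. Altogether there are at most $e^{Ck\log(2r)/r}\le e^{Ce_j}$ records, and each determines a set of at most $Ckr^d$ sites containing $\Lambda$. If $r>n$, then $T$ itself has at most $kr^d$ sites.

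In both cases the boundary faces of $A_j$ are chosen among $Ckr^d$ candidates, which leaves at most $e^{Ce_j}$ possibilities. They determine $A_j$ up to complementation. The resulting factor $2$ is absorbed, since $e_j\ge(j+1)kN^{1-d}\ge j+1$. This proves the claim.

*Chaining.* Write $X_A=\sum_{j=0}^J(X_{A_j}-X_{A_{j+1}})$, and let $y\ge1$. By (A.1), (A.3) and a union bound, except with conditional probability $\sum_je^{-ye_j}\le2e^{-ykN^{1-d}}$,

$$\max_{A\in\mathcal A_k}X_A\le C\sigma y\sum_j\sqrt{2^{3j/2}k\,e_j}=C\sigma yk\sum_j\sqrt{j+1}\;2^{-j(d-5/2)/2}\le C\sigma yk.$$

The series converges because $d\ge3$. Integrating over $y$, the conditional mean of $(\max_{\mathcal A_k}X_A-C\sigma k)_+$ is at most $C\sigma N^{d-1}e^{-kN^{1-d}}$.

Let $Z_1$ be the sum of these excesses over $k=2^ik_0$, $i\ge0$. Then $\mathbb EZ_1\le C\sigma N^{d-1}\le C\sigma n^{-2}|T|$. Given $\Lambda$, choose the least such $k\ge|\Lambda|$. This gives $X_A\le C\sigma(|\Lambda|+k_0)+Z_1$. Take $Z=\mathbb E'(C\sigma k_0+Z_1)$ and use Lemma A.1. ◇

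## References

[AP] M. Aizenman, R. Peled, A power-law upper bound on the correlations in the 2D random field Ising model, Comm. Math. Phys. **372** (2019)

[AW] M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, Comm. Math. Phys. **130** (1990)

[BIV] T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, J. Math. Phys. **41** (2000)

[BK] J. Bricmont, A. Kupiainen, Phase transition in the 3d random field Ising model, Comm. Math. Phys. **116** (1988)

[Bo] T. Bodineau, Translation invariant Gibbs states for the Ising model, Probab. Theory Relat. Fields **135** (2006)

[CGFS] F. Chung, R. Graham, P. Frankl, J. Shearer, Some intersection theorems for ordered sets and graphs, J. Combin. Theory A **43** (1986)

[CGGK] J.T. Cox, A. Gandolfi, P. Griffin, H. Kesten, Greedy lattice animals I: Upper bounds, Ann. Appl. Probab. **3** (1993)

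[CZLZ] Y. Chen, J. Zhou, R. Liu, H.-J. Zhou, The stability of long-range order in disordered systems: A generalized Ding–Zhuang argument, arXiv:2507.11445

[DLX] J. Ding, Y. Liu, A. Xia, Long range order for three-dimensional random field Ising model throughout the entire low temperature regime, arXiv:2209.13998

[DP] J.-D. Deuschel, A. Pisztora, Surface order large deviations for high-density percolation, Probab. Theory Relat. Fields **104** (1996)

[DSS] J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, Probab. Theory Relat. Fields **186** (2023)

[DZ] J. Ding, Z. Zhuang, Long range order for random field Ising and Potts models, arXiv:2110.04531

[FFS] D. Fisher, J. Fröhlich, T. Spencer, The Ising model in a random magnetic field, J. Stat. Phys. **34** (1984)

[FO] H. Föllmer, S. Orey, Large deviations for the empirical field of a Gibbs measure, Ann. Probab. **16** (1988)

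[GKPPS] T. Gunaratnam, D. Krachun, C. Panagiotis, R. Panis, F. Severo, Supercritical sharpness for the random cluster representation of real-valued spin models, arXiv:2608.18045

[GPPS1] T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition, arXiv:2211.00319

[GPPS2] T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, The supercritical phase of the $\varphi^4$ model is well behaved, arXiv:2501.05353

[Im] J. Imbrie, The ground state of the three-dimensional random-field Ising model, Comm. Math. Phys. **98** (1985)

[IM] Y. Imry, S.-K. Ma, Random-field instability of the ordered state of continuous symmetry, Phys. Rev. Lett. **35** (1975)

[JKK] B. Jahnel, D. Kamecke, C. Külske, Lattice random-field Widom–Rowlinson models, arXiv:2605.18744

[K] C. Külske, The continuous spin random field model: Ferromagnetic ordering in $d\ge3$, arXiv:math-ph/9806010

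[KS] R. Kotecký, S. Shlosman, First-order phase transitions in large entropy lattice models, Comm. Math. Phys. **83** (1982)

[LP] J. Lebowitz, E. Presutti, Statistical mechanics of systems of unbounded spins, Comm. Math. Phys. **50** (1976)

[LSS] T. Liggett, R. Schonmann, A. Stacey, Domination by product measures, Ann. Probab. **25** (1997)

[P] A. Pisztora, Surface order large deviations for Ising, Potts and percolation models, Probab. Theory Relat. Fields **104** (1996)

[SG] B. Simon, R. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Comm. Math. Phys. **33** (1973)

[Z] M. Zahradník, On the structure of low temperature phases in three dimensional spin models with random impurities: A general Pirogov–Sinai approach, IAAS Report No. 4, Berlin (1992)
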